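\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\proclaim}[2]{\medbreak\noindent{\bf #1} {\sl #2}\medbreak}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Mode locking in the Frenkel-Kontorova model]
{Mode locking in the Frenkel-Kontorova model: completeness without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Aubry's completeness conjecture for Frenkel-Kontorova chains whose
potential has negative Schwarzian derivative outside a finite set, and for the
piecewise linear standard map: the mean spacing of the ground states is
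rational for almost every tension. No hyperbolicity is assumed, and the
coupling may be arbitrarily small. It follows that the Aubry-Mather sets with
irrational rotation number fill zero area. The conjecture for arbitrary smooth
potentials is not settled here.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section*{Introduction}

A Frenkel-Kontorova chain is a sequence of points $x_n\in\R$ with formal energy
$$
\sum_n \frac12(x_{n+1}-x_n)^2+V(x_n)-c\,(x_{n+1}-x_n),
$$
where the potential $V$ has period $1$ and the tension $c$ is a real parameter.
Its equilibria are the orbits of the area preserving twist map
$$
(x,p)\mapsto \big(x+p+V'(x),\ p+V'(x)\big).
$$
The ground states have a mean spacing $\rho(c)$, which is a continuous
non-decreasing function of $c$. Our subject is the value of $\rho(c)$ for a
typical tension.

\subsection{The devil's staircase}

The springs favor the spacing $c$, while the potential favors rational
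spacings. As a result, $\rho$ is usually constant on an interval at each
rational height, and its graph is a devil's staircase (Aubry \cite{A1}, Mather
\cite{M2}). The staircase is called {\it complete} if these steps have full
measure, that is, if $\rho(c)\in\Q$ for Lebesgue almost every $c$.

For small and sufficiently smooth potentials the staircase is incomplete,
because of KAM circles. Aubry conjectured that it is complete when the chain is
pinned and these circles have disappeared. A companion prediction in phase
space, due to MacKay, Meiss and Percival \cite{MMP} and to Chen \cite{Ch}, is
that the resonances then take up all of the area.

\subsection{The role of hyperbolicity}

Aubry \cite{A2} verified completeness in an exactly solvable model, in which
$V$ consists of one convex parabola per period and has a corner. Recently Shi
and Xue \cite{SX} proved it for twist maps whose minimal configurations form a
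uniformly hyperbolic set. This hypothesis holds at large coupling, for instance
for the standard map \cite{G}. As far as we know, all previous proofs of
completeness for these chains rely on hyperbolicity.

Much more is known for circle homeomorphisms. \'Swi\c atek \cite{Sw} proved
that a critical point forces the staircase to be complete, and Khanin and Vul
\cite{KV} treated maps with a break. Neither result involves hyperbolicity.
The tool in the critical case is the distortion of cross-ratios, which Yoccoz
\cite{Y} had brought into circle dynamics. It does not apply directly to a
twist map, where the dynamics on an Aubry-Mather set is only known to be
Lipschitz.

There are chains for which hyperbolicity does fail. The best known is the
piecewise linear standard map, studied by Wojtkowski \cite{W} and Bullett
\cite{Bu}, whose potential is made of two parabolas. Bullett showed that
invariant circles of all rotation numbers occur in this family.

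\subsection{Statements of the results}

Throughout the paper $V$ is $C^1$ and $V'$ is Lipschitz. We set
$$
F(x)=2x+V'(x),\qquad SF=\frac{F'''}{F'}-\frac32\Big(\frac{F''}{F'}\Big)^2 .
$$
We say that $V$ has {\it negative Schwarzian derivative} if there is a periodic
set $\Sigma\subset\R$, finite modulo $1$ and possibly empty, such that
\begin{enumerate}
\item on each component of $\R\setminus\Sigma$, $V$ is $C^4$ and $V''$ is
uniformly continuous;
\item $SF(x)<0$ whenever $x\notin\Sigma$ and $F'(x)>0$.
\end{enumerate}

\proclaim{Theorem A.}{If $V$ has negative Schwarzian derivative, then
$\rho(c)$ is rational for almost every $c$.}

The theorem applies to $kV$ {\it for every} $k>0$ as soon as $V$ satisfies (1)
and, at each point outside $\Sigma$, $V''''\le0$ and $(V''',V'''')\ne(0,0)$. One
example is the periodic extension of $-x^2(1-x)^2$ from $[0,1]$, which has a
Lipschitz second derivative. Another is any periodic cubic spline whose pieces
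have degree exactly $3$; these splines are dense among $C^2$ potentials. There
are also analytic examples, such as the standard map, $F'(x)=2+k\cos2\pi x$,
with $k\ge2$.

Our second result covers the piecewise linear standard map, where $SF$ vanishes
identically.

\proclaim{Theorem B.}{If $V$ is not constant and $V''$ is constant on each of
two complementary arcs of the circle, then $\rho(c)$ is rational for almost
every $c$.}

In particular, completeness holds at the parameters where Bullett's circles
exist. Both theorems have a counterpart in phase space.

\proclaim{Corollary C.}{For the potentials of Theorems A and B, the union of
the Aubry-Mather sets with irrational rotation number has zero area.}

The main new ingredient is an exact inequality (Corollary \ref{flux}). It
says that the logarithm of the cross-ratio of four ordered equilibria is a
superharmonic function of $n$, up to the cross-ratio distortion of $F$. It
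needs no regularity of the Aubry-Mather set.

\subsection{Smooth potentials}

We do not prove the conjecture for all potentials. In particular, we say
nothing about completeness for the standard map between the breakup of its last
invariant circle and $k=2$. Half of our argument (Theorem \ref{ac}) is valid
for every potential. The other half uses the sign of $SF$. Some such
restriction is unavoidable, since Theorem A does not assume that invariant
circles are absent, and its conclusion fails in the KAM regime.

\section{General definitions}

\subsection{Notation}

Let $\T=\R/\Z$, and let $\|t\|$ be the distance from $t$ to $\Z$. Lebesgue
measure is denoted by $|\cdot|$, and integrals without limits are taken over
one period. We let
$$
H(x,y)=\frac12(y-x)^2+V(x),\qquad L=2+\Lip(V').
$$
Thus $L$ is a Lipschitz constant for $F$. An {\it equilibrium} is a sequence
such that
\begin{equation}\label{eq}
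x_{n+1}+x_{n-1}=F(x_n),\qquad n\in\Z .
\end{equation}

\subsection{Cross-ratios}

A {\it quadruple} is a point $X=(x_1,x_2,x_3,x_4)\in\R^4$ with
$x_1<x_2<x_3<x_4$. Quadruples are added, and maps act on them, coordinatewise.
Let
$$
b(X)=x_3-x_2,\qquad
\ell(X)=\log\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)} .
$$
Equally spaced points have $\ell=-\log4$.

\begin{lemma}\label{schw}
Let $f$ be $C^3$ on an interval $I$, with $f'>0$, and let $X$ be a quadruple in
$I$.
\begin{enumerate}
\item If $Sf\le0$ on $I$, then $\ell(f(X))\le\ell(X)$.
\item If all points of $X$ tend to $x\in I$, then
$$
\ell(f(X))-\ell(X)=(x_3-x_2)(x_4-x_1)\Big(\frac16Sf(x)+o(1)\Big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first item is the classical fact \cite[\S IV.1]{MS} that such a map does not
decrease
$$
\frac{(x_3-x_2)(x_4-x_1)}{(x_2-x_1)(x_4-x_3)}=e^{-\ell(X)}-1 .
$$
For the second, write $f_{ij}$, $f_{ijk}$, $f_{1234}$ for the divided
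differences at the points of $X$. The left side equals
$\log(f_{12}f_{34}/f_{13}f_{24})$, and
$$
f_{12}f_{34}-f_{13}f_{24}=(x_3-x_2)(x_4-x_1)(f_{23}f_{1234}-f_{123}f_{234}).
$$
The last factor tends to $f'f'''/6-(f'')^2/4=(f')^2Sf/6$.
\end{proof}

\subsection{Monotone functions}\label{mono}

We will use two facts from Lebesgue's differentiation theory. A non-decreasing
function is differentiable almost everywhere, and its derivative is the density
of the absolutely continuous part of its Stieltjes measure. The singular part
is carried by the set where the symmetric derivative is $+\infty$.

\section{Ground states}

\subsection{Aubry-Mather theory}

A sequence $(x_n)$ is {\it minimal} if no modification of finitely many terms
decreases $\sum H(x_n,x_{n+1})$. Minimal sequences are equilibria. We recall
the results of Aubry and Le Daeron \cite{AL} and Mather \cite{M1,M2}. They do
not require $V$ to be $C^2$; see \cite{Ba,MF}.

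\begin{thm}\label{AM}
Every minimal sequence has a rotation number $\omega=\lim x_n/n$, and every
$\omega\in\R$ occurs. The mean of $H(x_n,x_{n+1})$ along the sequence is a
strictly convex function $\beta(\omega)$. The Legendre transform $\alpha$ of
$\beta$ is $C^1$, and
\begin{equation}\label{alpha}
\alpha(c)=-\lim_{n\to\infty}\frac1n\min_{x_0,\dots,x_n}
\sum_{j=0}^{n-1}\big(H(x_j,x_{j+1})-c(x_{j+1}-x_j)\big).
\end{equation}
For irrational $\omega$ there is a strictly increasing, right continuous
function $h$, with $h(\theta+1)=h(\theta)+1$, such that $x_n=h(\theta+n\omega)$
is minimal for every $\theta$. It is unique up to a translation of $\theta$,
and
\begin{equation}\label{beta}
\beta(\omega)=\int H\big(h(\theta),h(\theta+\omega)\big)\,d\theta .
\end{equation}
\end{thm}

The mean spacing is $\rho=\alpha'$, which maps $\R$ onto $\R$. We must show that
the Borel set
$$
E=\{c\in\R:\ \rho(c)\notin\Q\}
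$$
has measure zero.

\subsection{The hull function}

Fix an irrational $\omega$. We call $h$ the {\it hull function} and $\theta$
the {\it phase}. The {\it Aubry-Mather set} is the closure in $\T\times\R$ of
the set of points $(h(\theta),h(\theta)-h(\theta-\omega))$.

Let $M$ be the closure of $h(\R)$. It has no isolated points, and the components
of its complement are called {\it gaps}. The {\it Mather measure} $\mu$ is the
image of Lebesgue measure under $h$. Its distribution function
$\Theta(x)=\sup\{\theta:h(\theta)\le x\}$ is continuous, is constant on the
closure of each gap, and satisfies $\Theta(h(\theta))=\theta$. We write
$\xi=h'$, which is finite almost everywhere and integrable over a period.

For $\theta<\theta'$, let $J_n=h(\theta'+n\omega)-h(\theta+n\omega)>0$. By
\eqref{eq},
$$
J_1+J_{-1}=F(h(\theta'))-F(h(\theta))\le LJ_0 .
$$
The same holds at every $n$, so consecutive $J_n$ have ratio at most $L$. This
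gives
\begin{align}
&\xi(\theta\pm\omega)\le L\,\xi(\theta)\quad\text{almost everywhere},
\label{lip}\\
&F(x')-F(x)\ge\frac2L(x'-x)\quad\text{for $x<x'$ in $M$}. \label{expand}
\end{align}

\begin{lemma}\label{xi}
If $\mu$ is not singular, then $\xi>0$ almost everywhere. If $\mu=m\,dx$, then
$\int\xi^{-2}\,d\theta=\int m^3\,dx$.
\end{lemma}

\begin{proof}
The set $Y$ where $0<\Theta'<\infty$ carries the absolutely continuous part of
$\mu$, so $h^{-1}(Y)$ has positive measure. Differentiating
$\Theta(h(\theta))=\theta$ gives $\xi=1/\Theta'\circ h$ almost everywhere on
$h^{-1}(Y)$. By \eqref{lip} the set $\{\xi>0\}$ is invariant under the rotation
by $\omega$, so it has full measure. If $\mu=m\,dx$, then $h^{-1}(Y)$ has full
measure and $\int\xi^{-2}\,d\theta=\int m^2\,d\mu$.
\end{proof}

\subsection{Strategy}

The proofs compare what is true for typical tensions with what is possible at a
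single rotation number.

(1) Since $\rho$ is monotone, its derivative is finite almost everywhere. In
\S\ref{typ} we deduce that for almost every $c\in E$ the Mather measure has a
density in $L^3$. The hull function is then nearly affine at small scales
around most phases.

(2) In \S\ref{cross} we follow four ground states whose phases are $r$ apart,
for a time of order $1/r$. A negative Schwarzian derivative bends the graph of
$n\mapsto\ell$ by a definite amount during this time. Hence the four points
cannot be nearly equally spaced most of the time, and every irrational Mather
measure is singular.

(3) For two parabolas there is no such bending. In \S\ref{two} we show instead
that the effects of the two jumps of $V''$ cannot cancel.

\section{Typical tensions}\label{typ}

In this section $V$ is an arbitrary potential. For $c\in E$ we use the notation
above with $\omega=\rho(c)$, and we write $\mu_c$ for the Mather measure.

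\subsection{An ordered family of solutions}

We need solutions of the discrete Hamilton-Jacobi equation that depend
monotonically on $c$. Such families were studied by Arnaud and Zavidovique
\cite{AZ}, who also related their derivative in $c$ to the semiconjugacy
$\Theta$. We give a short construction, valid in our regularity, in Appendix
\ref{app}.

\begin{prop}\label{family}
There is a continuous function $(x,c)\mapsto u_c(x)$ on $\R^2$ such that
\begin{enumerate}
\item $u_c(0)=0$ and $u_c(x+1)=u_c(x)+c$;
\item $u_c(y)=\min_x\{u_c(x)+H(x,y)\}+\alpha(c)$;
\item $u_{c'}-u_c$ is non-decreasing whenever $c<c'$.
\end{enumerate}
\end{prop}

By (2), $u_c(y)-y^2/2$ is a minimum of affine functions, so it is concave. Let
$\gamma_c$ be the right derivative of $u_c$. It is periodic with mean $c$, it is
jointly Borel in $(x,c)$, and by (3) it is non-decreasing in $c$ at every $x$.
By (1) and (3), $u_c(x)$ is $1$-Lipschitz in $c$ for $0\le x\le1$. Let
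$$
R_c(x,y)=u_c(x)+H(x,y)+\alpha(c)-u_c(y)\ \ge0 .
$$

\begin{lemma}\label{mean}
For $c\in E$ and $c'\in\R$,
\begin{equation}\label{meanR}
\int R_{c'}\big(h(\theta),h(\theta+\omega)\big)\,d\theta
=\alpha(c')-\alpha(c)-\omega(c'-c).
\end{equation}
In particular $R_c(h(\theta),h(\theta+\omega))=0$ for every $\theta$.
\end{lemma}

\begin{proof}
The function $u_{c'}(h(\theta))-c'\theta$ is periodic. So by \eqref{beta} the
integral equals $\beta(\omega)+\alpha(c')-c'\omega$. Since
$\omega=\alpha'(c)$, we have $\beta(\omega)=c\omega-\alpha(c)$, which gives
\eqref{meanR}. For $c'=c$ the integrand is non-negative, right continuous and of
mean zero.
\end{proof}

\subsection{Varying the tension}

\begin{lemma}\label{deriv}
If $c\in E$ and $x<x'$, then
$\partial_c\big(u_c(x')-u_c(x)\big)$ exists and equals $\mu_c([x,x'])$.
\end{lemma}

\begin{proof}
For $c'\ne c$, let $w=(u_{c'}-u_c)/(c'-c)$. This function is non-decreasing,
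with $w(0)=0$ and $w(x+1)=w(x)+1$. Let $\psi=w\circ h$. Subtracting $R_c$ from
$R_{c'}$ and using Lemma \ref{mean}, we get
$$
\psi(\theta+\omega)-\psi(\theta)=
\frac{\alpha(c')-\alpha(c)-R_{c'}(h(\theta),h(\theta+\omega))}{c'-c}.
$$
By \eqref{meanR}, the right side tends to $\omega$ in $L^1$ as $c'\to c$.

By Helly's theorem, every sequence $c'\to c$ has a subsequence along which
$\psi$ converges pointwise to a non-decreasing function $\psi_0$. The periodic
function $\psi_0(\theta)-\theta$ is invariant almost everywhere under the
rotation by $\omega$. Hence it equals a constant $\kappa$ almost everywhere, and
then everywhere by monotonicity.

For all $x$ and $\epsilon>0$ we have
$h(\Theta(x)-\epsilon)\le x\le h(\Theta(x)+\epsilon)$. So
$w(x)\to\Theta(x)+\kappa$ along the subsequence, and
$w(x')-w(x)\to\Theta(x')-\Theta(x)$. This limit does not depend on the
subsequence.
\end{proof}

The next lemma is a discrete form of an estimate of Evans and Gomes \cite{EG}.

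\begin{lemma}\label{L2}
For $c\in E$ and $c'\in\R$,
$$
\int(\gamma_{c'}-\gamma_c)^2\,d\mu_c\le
2L\big(\alpha(c')-\alpha(c)-\omega(c'-c)\big).
$$
Moreover, the Aubry-Mather set of rotation number $\rho(c)$ lies in the graph of
$\gamma_c$.
\end{lemma}

\begin{proof}
Fix $x,y\in\R$. The function $t\mapsto R_{c'}(t,y)$ is non-negative, and it
becomes concave when $Lt^2/2$ is subtracted. Let
$p=\gamma_{c'}(x)+\partial_1H(x,y)$ be its right derivative at $x$. Then
$0\le R_{c'}(x,y)+ps+Ls^2/2$ for all $s\in\R$, so
\begin{equation}\label{semi}
\big(\gamma_{c'}(x)+\partial_1H(x,y)\big)^2\le2LR_{c'}(x,y).
\end{equation}
In particular $R_c(x,y)=0$ implies
$\gamma_c(x)=-\partial_1H(x,y)=y-x-V'(x)$. This applies to
$(x,y)=(h(\theta),h(\theta+\omega))$ and to limits of such pairs, and together
with \eqref{eq} it proves the second assertion. For these pairs, the left side
of \eqref{semi} is $(\gamma_{c'}(x)-\gamma_c(x))^2$. Now integrate in $\theta$
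and use \eqref{meanR}.
\end{proof}

\subsection{Absolute continuity}

In the theory of ergodic Schr\"odinger operators, a finite derivative of the
rotation number gives integrability of generalized eigenfunctions (Kotani
\cite{K}, Deift and Simon \cite{DS}). The following statement plays the same
role here.

\begin{thm}\label{ac}
For almost every $c\in E$, the measure $\mu_c$ has a density $m$, and
$$
\int m^3\,dx\le L\rho'(c)<\infty .
$$
\end{thm}

\begin{proof}
Let $\pi_x$ be the Stieltjes measure of $c\mapsto\gamma_c(x)$, and define a
measure on $[0,1)\times\R$ by $\Pi=\pi_x(dc)\,dx$. For an interval
$I=[x,x')\subset[0,1)$, the measure $\Pi(I\times\cdot\,)$ is the Stieltjes
measure of the Lipschitz function
$$
c\mapsto\int_I\gamma_c=u_c(x')-u_c(x).
$$
So Lemma \ref{deriv} gives a second disintegration:
\begin{equation}\label{disint}
\Pi=\mu_c(dx)\,dc\quad\text{on }[0,1)\times E .
\end{equation}

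Define a Borel function with values in $[0,\infty]$ by
$$
m(x,c)=\liminf_{j\to\infty}\frac j2\big(\gamma_{c+1/j}(x)-\gamma_{c-1/j}(x)\big).
$$
Let $c\in E$ be a point where $\rho$ is differentiable. By Lemma \ref{L2}, the
norm of $\gamma_{c+t}-\gamma_c$ in $L^2(\mu_c)$ is at most
$|t|\,(\sqrt{L\rho'(c)}+o(1))$ as $t\to0$. The triangle inequality and Fatou's
lemma give
\begin{equation}\label{m2}
\int m(x,c)^2\,d\mu_c(x)\le L\rho'(c).
\end{equation}
By \eqref{disint}, $m$ is therefore finite $\Pi$-almost everywhere on
$[0,1)\times E$.

By \S\ref{mono}, $\pi_x$ is the sum of $m(x,c)\,dc$ and a measure carried by
$\{c:m(x,c)=\infty\}$. Hence $\Pi=m\,dx\,dc$ on $[0,1)\times E$. Comparing with
\eqref{disint}, we obtain $\mu_c=m(x,c)\,dx$ for almost every $c\in E$. Then
\eqref{m2} is the required estimate.
\end{proof}

\section{Cross-ratios along the chain}\label{cross}

\subsection{A concavity inequality}

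The restriction $g$ of the twist map to an invariant graph satisfies
$g+g^{-1}=F$. Herman \cite{H} combined this relation with the Schwarzian
derivative to estimate invariant curves. The next lemma takes the place of such
computations when no derivatives are available.

\begin{lemma}\label{jensen}
For any two quadruples $X$ and $Y$,
$$
b(X)\,\ell(X)+b(Y)\,\ell(Y)\le\big(b(X)+b(Y)\big)\,\ell(X+Y).
$$
\end{lemma}

\begin{proof}
Let $s(X)=(x_2-x_1)/b(X)$ and $t(X)=(x_4-x_3)/b(X)$. Then
$$
\ell=\phi(s)+\phi(t),\qquad\text{where }\phi(s)=\log\frac s{1+s}.
$$
The function $\phi$ is concave on $(0,\infty)$. Moreover $s(X+Y)$ is the average
of $s(X)$ and $s(Y)$ with weights proportional to $b(X)$ and $b(Y)$, and the
same is true of $t$.
\end{proof}

\begin{cor}\label{flux}
Let $(X_n)$ be a sequence of quadruples whose coordinates are equilibria. Write
$b_n=b(X_n)$, $\ell_n=\ell(X_n)$ and
$$
\Phi_n=b_nb_{n+1}(\ell_{n+1}-\ell_n).
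$$
Then
$$
\Phi_n-\Phi_{n-1}\le
-\,b_n(b_{n+1}+b_{n-1})\big(\ell(X_n)-\ell(F(X_n))\big).
$$
\end{cor}

\begin{proof}
We have
$$
\Phi_n-\Phi_{n-1}=b_n\big(b_{n+1}\ell_{n+1}+b_{n-1}\ell_{n-1}
-(b_{n+1}+b_{n-1})\ell_n\big).
$$
Apply Lemma \ref{jensen} to $X_{n+1}+X_{n-1}=F(X_n)$.
\end{proof}

We call $\Phi_n$ the {\it flux}. By Lemma \ref{schw}, it cannot increase at a
time when $X_n$ lies in an interval where $F$ is $C^3$ with $F'>0$ and
$SF\le0$.

\subsection{Exceptional phases}

For the rest of this section, $V$ has negative Schwarzian derivative and
$\omega$ is any irrational number. Let
$$
Z=\Sigma\cup\{x\notin\Sigma:\ F'(x)\le0\},\qquad \mathcal S=\Theta(Z).
$$
The set $\R\setminus Z$ is open, and on it $F$ is $C^3$ with $F'>0$ and $SF<0$.

\begin{lemma}\label{finite}
The set $\mathcal S$ is finite modulo $1$. If $[\theta,\theta']$ is disjoint
from $\mathcal S$, then $[h(\theta),h(\theta')]$ is disjoint from $Z$.
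\end{lemma}

\begin{proof}
Since $M$ has no isolated points, \eqref{expand} shows that $F'\ge2/L$ on
$M\setminus\Sigma$. Choose $\delta>0$ such that $|F'(x)-F'(y)|<2/L$ whenever $x$
and $y$ lie in the same component of $\R\setminus\Sigma$ and $|x-y|<\delta$.

A point of $Z\setminus\Sigma$ lies in a gap. Either the closure of this gap
meets $\Sigma$, or its length is at least $\delta$. There are finitely many such
gaps modulo $1$, and $\Theta$ is constant on each of them. This proves the first
assertion. The second holds because $\Theta$ maps $[h(\theta),h(\theta')]$ onto
$[\theta,\theta']$.
\end{proof}

\subsection{Singularity of Mather measures}

The corresponding result for critical circle maps is due to Graczyk and
\'Swi\c atek \cite{GS}.

\begin{thm}\label{sing}
If $V$ has negative Schwarzian derivative, then the Mather measure is singular
for every irrational rotation number.
\end{thm}

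\begin{proof}
Suppose not. By Lemma \ref{xi}, $\xi>0$ almost everywhere. For $r>0$ consider
the quadruple
$$
X(\theta)=\big(h(\theta),h(\theta+r),h(\theta+2r),h(\theta+3r)\big),
$$
and write $b(\theta)=b(X(\theta))$. Define three periodic functions by
\begin{align*}
A_r(\theta)&=\big|\ell(X(\theta))+\log4\big|,\\
P_r(\theta)&=\frac{r^2}{b(\theta)\,b(\theta+\omega)},\\
D_r(\theta)&=r^{-4}\,b(\theta)\big(b(\theta+\omega)+b(\theta-\omega)\big)
\big(\ell(X(\theta))-\ell(F(X(\theta)))\big).
\end{align*}
Here $F(X(\theta))=X(\theta+\omega)+X(\theta-\omega)$ is always a quadruple.

For almost every $\theta$, we have $h(\theta)\notin Z$, and $h$ has a finite
positive derivative at $\theta$ and at $\theta\pm\omega$. At such a phase, as
$r\to0$, Lemma \ref{schw}(2) gives
\begin{gather*}
A_r(\theta)\to0,\qquad
P_r(\theta)\to\frac1{\xi(\theta)\xi(\theta+\omega)}>0,\\
D_r(\theta)\to-\frac12\,\xi(\theta)^3
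\big(\xi(\theta+\omega)+\xi(\theta-\omega)\big)\,SF(h(\theta))>0 .
\end{gather*}
Let $\bar t=\min\{\max\{t,0\},1\}$. By bounded convergence, $\bar A_r$,
$\bar P_r$ and $\bar D_r$ converge in $L^1(\T)$. The integrals of their limits
are $0$, $P$ and $D$ respectively, where $0<P,D\le1$.

\smallskip
{\it Choice of the phase.} Let $s$ be the number of points of $\mathcal S$
modulo $1$, and put
$$
\eta=\frac1{50(s+1)},\qquad \epsilon=\frac{\eta^2PD}{20},\qquad
N=\lfloor\eta/r\rfloor .
$$
Divide $\{0,\dots,7N-1\}$ into consecutive blocks $B_1,\dots,B_7$ of length $N$.
We claim that for small $r$ there is a phase $\theta$ such that, with
$\theta_n=\theta+n\omega$:
\begin{enumerate}
\item[(a)] $[\theta_n,\theta_n+3r]\cap\mathcal S=\emptyset$ for $0\le n<7N$;
\item[(b)] each block contains a time $n$ with $A_r(\theta_n)<\epsilon$;
\item[(c)] for each $j$,
$$
\sum_{n\in B_j}\bar P_r(\theta_n)\ge\frac{NP}2,\qquad
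\sum_{n\in B_j}\bar D_r(\theta_n)\ge\frac{ND}2 .
$$
\end{enumerate}
Indeed, (a) fails on a set of measure at most $21Nrs<1/2$. The averages of
$\bar A_r$, $\bar P_r$ and $\bar D_r$ over any one block converge in $L^1$ to
$0$, $P$ and $D$ as $r\to0$. This follows from the mean ergodic theorem applied
to the limit functions, since averaging does not increase the $L^1$ norm. So the
measure of the set where (b) or (c) fails tends to zero.

\smallskip
{\it The flux.} Apply Corollary \ref{flux} to $X_n=X(\theta_n)$. By (a) and
Lemmas \ref{finite} and \ref{schw}(1), we have $D_r(\theta_n)\ge0$ for
$0\le n<7N$. Hence in this range
$$
\Phi_n-\Phi_{n-1}\le-r^4\bar D_r(\theta_n)\le0 .
$$
Summing over $B_4$ and using (c), we get
$\Phi_{3N-1}-\Phi_{4N-1}\ge r^4ND/2$. Since the flux is non-increasing, either
$$
\Phi_n\ge\frac{r^4ND}4\ \text{ on }B_1\cup B_2\cup B_3,\qquad\text{or}\qquad
\Phi_n\le-\frac{r^4ND}4\ \text{ on }B_5\cup B_6\cup B_7 .
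$$
In the first case, take $n'\in B_1$ and $n''\in B_3$ as in (b). Then
$|\ell_{n''}-\ell_{n'}|<2\epsilon=\eta^2PD/10$. On the other hand, using (c) for
$B_2$,
$$
\ell_{n''}-\ell_{n'}=\sum_{n'\le n<n''}\Phi_n\,r^{-2}P_r(\theta_n)
\ge\frac{(Nr)^2PD}8 .
$$
As $Nr\to\eta$, this is a contradiction for small $r$. The second case is
excluded in the same way, with $B_5$, $B_6$ and $B_7$.
\end{proof}

\section{Two parabolas}\label{two}

Let $V$ be as in Theorem B. Since $V''$ has mean zero and $V$ is not constant,
$F'$ takes two values, both different from $2$. Let $\Delta>0$ be their
difference, and let $z_1,z_2$ be the endpoints of the two arcs.

\begin{thm}\label{pl}
For no irrational rotation number does the Mather measure have a density in
$L^3$.
\end{thm}

\begin{proof}
Suppose that it does. By Lemma \ref{xi}, $\xi>0$ almost everywhere and
$\xi^{-2}$ is integrable. Differentiating \eqref{eq} gives, almost everywhere,
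\begin{equation}\label{jac}
\xi(\theta+\omega)+\xi(\theta-\omega)=a(\theta)\,\xi(\theta),
\qquad a=F'\circ h .
\end{equation}
The step function $a$ can only jump at $t_1=\Theta(z_1)$ and $t_2=\Theta(z_2)$.
If $t_1=t_2$ in $\T$, then $a$ is almost everywhere a constant different from
$2$, and integrating \eqref{jac} gives a contradiction. So $t_1\ne t_2$, and
both jumps have size $\Delta$.

Choose $A$ with $|\{\theta\in\T:\xi>A\}|\le10^{-4}$, and let
$$
B=40\int\xi^{-2},\qquad C=1+20LA^2(1+B),\qquad
\epsilon=\frac{\min\{1,\Delta\}}{5LC}.
$$
Let $q$ be a large denominator of a convergent of $\omega$, so that
$\|n\omega\|>1/(2q)$ for $0<|n|<q$. Put $\delta=1/(4q)$ and
$N=\lfloor(q-1)/2\rfloor$. For $\theta\in I=(t_1-\delta,t_1)$, write
$$
\xi_n=\xi(\theta+n\omega),\qquad
v_n=\frac{\xi(\theta+\delta+n\omega)}{\xi(\theta+n\omega)} .
$$
Call a time $n$ {\it good} if $\xi_n\le A$ and $|v_n-1|\le\epsilon$.

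\smallskip
{\it Choice of the phase.} The intervals $I+n\omega$, $|n|\le N$, are disjoint
in $\T$. So for any $\varphi\ge0$, the mean over $I$ of
$\sum_{|n|\le N}\varphi(\theta+n\omega)$ is at most $4q\int\varphi$. Also
$\xi(\,\cdot+\delta)/\xi\to1$ in measure as $\delta\to0$. For large $q$,
Markov's inequality then shows that each of the following holds on at least
nine tenths of $I$:
\begin{enumerate}
\item[(a)] at most $q/100$ times in $[-N,N]$ are not good;
\item[(b)] $\sum_{|n|\le N}\xi_n^{-2}\le Bq$;
\item[(c)] $\xi_0^2\ge1/q$.
\end{enumerate}
For (c), the proportion of $I$ where it fails is at most $4\int_I\xi^{-2}$,
which tends to zero. Fix $\theta\in I$ satisfying (a), (b) and (c), and such
that \eqref{lip} and \eqref{jac} hold, with $0<\xi<\infty$, along the orbits of
$\theta$ and $\theta+\delta$.

\smallskip
{\it The Wronskian.} Let $W_n=\xi_n\xi_{n+1}(v_{n+1}-v_n)$. By \eqref{jac},
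\begin{equation}\label{wr}
W_n-W_{n-1}=\big(a(\theta+\delta+n\omega)-a(\theta+n\omega)\big)\,\xi_n^2v_n .
\end{equation}
The intervals $[\theta,\theta+\delta]+n\omega$, $|n|<N$, are disjoint in $\T$.
The one with $n=0$ contains $t_1$, and for large $q$ it does not contain $t_2$.
So in this range the right side of \eqref{wr} vanishes except at $n=0$ and at
most one other time $k$. Reversing time if necessary, we assume $k>0$; if there
is no such time, we set $k=N$.

Call an integer interval $[n_1,n_2]\subset[-N,N]$ a {\it stretch} if $W_n$ has a
constant value $W$ for $n_1\le n<n_2$. Thus $[-N,0]$, $[0,k]$ and $[k,N]$ are
stretches, and $v$ is monotone on each of them. We claim that on a stretch with
$n_2-n_1\ge q/5$,
\begin{equation}\label{long}
|W|\le\frac{C\epsilon}q,\qquad |v_n-1|\le C\epsilon\quad(n_1\le n\le n_2).
\end{equation}
To see this, let $n'$ and $n''$ be the first and last good times of the
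stretch. By (a), there are at least $q/10$ good times in $[n',n'')$, and at each
of them $\xi_n\xi_{n+1}\le LA^2$ by \eqref{lip}. Hence
$$
2\epsilon\ge|v_{n''}-v_{n'}|=|W|\sum_{n'\le n<n''}\frac1{\xi_n\xi_{n+1}}
\ge\frac{|W|\,q}{10LA^2}.
$$
So $|W|\le20LA^2\epsilon/q$. By (b), $v$ varies by at most
$|W|Bq\le20LA^2B\epsilon$ on the whole stretch. This proves \eqref{long}.

\smallskip
{\it The two jumps do not cancel.} Apply \eqref{long} to $[-N,0]$. With (c), it
gives $|v_0-1|\le C\epsilon$ and $|W_{-1}|\le C\epsilon\,\xi_0^2$. Since
$C\epsilon\le\min\{1,\Delta\}/10$, equation \eqref{wr} yields
$|W_0|\ge\Delta\xi_0^2/2$. As $v$ is monotone on $[0,k]$,
$$
|v_k-v_0|\ge|v_1-v_0|=\frac{|W_0|}{\xi_0\xi_1}\ge\frac\Delta{2L}.
$$
But one of the stretches $[0,k]$ and $[k,N]$ has length at least $N/2\ge q/5$,
and both contain $k$. So $|v_k-1|\le C\epsilon$ by \eqref{long}, and
$$
|v_k-v_0|\le2C\epsilon\le\frac{2\Delta}{5L},
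$$
a contradiction.
\end{proof}

\section{Main Theorems}

\subsection{Proof of Theorem A}

By Theorem \ref{ac}, $\mu_c$ is absolutely continuous for almost every $c\in E$.
By Theorem \ref{sing}, it is singular for every $c\in E$. Hence $|E|=0$. \qed

\subsection{Proof of Theorem B}

By Theorem \ref{ac}, $\mu_c$ has a density in $L^3$ for almost every $c\in E$.
By Theorem \ref{pl}, this happens for no $c\in E$. Hence $|E|=0$. \qed

\subsection{Proof of Corollary C}

Given $\epsilon>0$, cover $E$ by intervals $[c_i,c_i']$ of total length less
than $\epsilon$. Every irrational number equals $\rho(c)$ for some $c\in E$, and
by Lemma \ref{L2} the corresponding Aubry-Mather set lies in the graph of
$\gamma_c$. If $c\in[c_i,c_i']$, this graph is contained in
$$
\{(x,p)\in\T\times\R:\ \gamma_{c_i}(x)\le p\le\gamma_{c_i'}(x)\},
$$
which has area $c_i'-c_i$. So the union of these Aubry-Mather sets has outer
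measure less than $\epsilon$. \qed

\appendix

\section{Construction of the ordered family}\label{app}

We prove Proposition \ref{family} by the vanishing discount method of Lions,
Papanicolaou and Varadhan \cite{LPV}. For $0<\lambda<1$ and $c\in\R$, the
operator
$$
T_cv(y)=\min_{x\in\R}\{\lambda v(x)+H(x,y)-c(y-x)\}
$$
is a contraction of $C(\T)$. Let $v_c^\lambda$ be its fixed point, and let
$$
u_c^\lambda(x)=v_c^\lambda(x)-v_c^\lambda(0)+cx .
$$
These functions satisfy item (1).

\subsection{Monotonicity}

Fix $c_1<c_2$. Say that $v_1,v_2\in C(\T)$ are {\it ordered} if
$v_2(x)-v_1(x)+(c_2-c_1)x$ is non-decreasing. We claim that $T_{c_1}v_1$ and
$T_{c_2}v_2$ are then ordered as well. Put
$$
\varphi_i(x)=\lambda v_i(x)+c_ix+V(x),\qquad
U_i(y)=T_{c_i}v_i(y)+c_iy=\min_x\Big\{\varphi_i(x)+\frac12(y-x)^2\Big\}.
$$
The difference
$$
\varphi_2(x)-\varphi_1(x)=\lambda\big(v_2(x)-v_1(x)+(c_2-c_1)x\big)
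+(1-\lambda)(c_2-c_1)x
$$
is non-decreasing. Given $y_1<y_2$, we have to show that
\begin{equation}\label{order}
U_2(y_1)+U_1(y_2)\le U_1(y_1)+U_2(y_2).
\end{equation}
Let $x_i$ realize the minimum in $U_i(y_i)$. There are two cases.

If $x_2\le x_1$, use $x_2$ to bound $U_2(y_1)$ and $x_1$ to bound $U_1(y_2)$.
The left side of \eqref{order} minus the right side is then at most
$(y_2-y_1)(x_2-x_1)\le0$.

If $x_1<x_2$, use $x_1$ to bound $U_2(y_1)$ and $x_2$ to bound $U_1(y_2)$. The
same difference is at most
$(\varphi_2-\varphi_1)(x_1)-(\varphi_2-\varphi_1)(x_2)\le0$.

This proves the claim. Iterating from $v_1=v_2=0$, we conclude that the family
$u_c^\lambda$ satisfies item (3).

\subsection{Passing to the limit}

The function $v_c^\lambda$ is periodic and $v_c^\lambda(y)-y^2/2$ is concave, so
$v_c^\lambda$ is $1$-Lipschitz. By (1) and (3), $u_c^\lambda(x)$ is
$1$-Lipschitz in $c$ for $0\le x\le1$. So along some sequence $\lambda\to1$, the
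functions $u_c^\lambda(x)$ converge locally uniformly in $(x,c)$. The limit
$u_c(x)$ is continuous and satisfies (1) and (3).

Let $v_c(x)=u_c(x)-cx$. The fixed point equation can be written as
\begin{multline*}
v_c^\lambda(y)-v_c^\lambda(0)+(1-\lambda)v_c^\lambda(0)\\
=\min_x\big\{\lambda\big(v_c^\lambda(x)-v_c^\lambda(0)\big)+H(x,y)-c(y-x)\big\}.
\end{multline*}
Hence $(1-\lambda)v_c^\lambda(0)$ converges along the same sequence, say to
$-\kappa$, and
$$
v_c(y)=\min_x\{v_c(x)+H(x,y)-c(y-x)\}+\kappa .
$$
Iterating this identity $n$ times and using that $v_c$ is bounded, we get
$\kappa=\alpha(c)$ from \eqref{alpha}. This is item (2). \qed

\end{document}
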